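\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
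\newcommand{\cU}{\mathcal{U}}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\vphi}{\varphi}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\emb}{\hookrightarrow}
\newcommand{\semb}{\hookrightarrow_{\mathrm{s}}}
\newcommand{\scong}{\cong_{\mathrm{s}}}
\newcommand{\IIone}{\mathbf{II}_{\mathbf{1}}}
\newcommand{\subg}{\leqslant}
\newcommand{\Gt}{\widetilde{\Gamma}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\At}{\widetilde{A}}
\newcommand{\It}{\widetilde{I}}
\newcommand{\Bt}{\widetilde{B}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf The intervals of the embeddability order\\[0.5ex] on II$_1$ factors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
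\end{center}

\begin{abstract}\noindent
We determine all closed intervals of the embeddability order on separable II$_1$ factors, and of its stable version. They are exactly the partially ordered sets that have a least and a greatest element and arise from an analytic preorder. More precisely, for every analytic preorder $(X,\preceq)$ we construct pairwise nonisomorphic II$_1$ factors $(M_x)_{x \in X}$ such that $M_x \emb M_y$ iff $x \preceq y$, and such that every II$_1$ factor lying between two members of the family is isomorphic to a member. We obtain in particular a complete chain of II$_1$ factors indexed by $\R$ and, for every $n$, a II$_1$ factor that is mutually embeddable with exactly $n$ factors up to isomorphism.
\end{abstract}

\section{Introduction}

Most results on embeddings of II$_1$ factors say that one given factor does, or does not, embed into another. To describe embeddability as an \emph{order}, one needs more. Given $M_0 \emb M_1$, one has to find every II$_1$ factor $N$ with $M_0 \emb N \emb M_1$, knowing nothing about $N$ or about the two embeddings. These factors form a \emph{closed interval}. In this paper, we determine which partially ordered sets occur as closed intervals.

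The subject goes back to Murray and von Neumann \cite{MvN43}, who showed that the hyperfinite factor $R$ is a least element and left open whether the whole order collapses to a point. By Connes' theorem \cite{Con76}, no other II$_1$ factor embeds into $R$. Property~(T) \cite{CJ83} and the Cowling--Haagerup constant \cite{CH88} gave obstructions to embeddings between nonamenable factors, and Ozawa \cite{Oza02} proved that there is no greatest separable II$_1$ factor. With Popa's deformation/rigidity theory \cite{Pop03}, it became possible to describe all embeddings between certain factors, see e.g.\ \cite{Ioa10,PV21,CIOS24}.

The systematic study of the order was initiated by Popa and Vaes. In \cite[Theorem G]{PV21}, they realized every separable \emph{algebraic lattice} by a \emph{complete} family of II$_1$ factors, meaning that there are no other factors between its members. To our knowledge, this is the most general such result so far. It covers $\Z$ and all finite lattices. It covers neither $[0,1]$, nor any order that fails to be a lattice, nor a family containing two nonisomorphic, mutually embeddable factors. Without completeness, much more can be realized. Embeddability of countable groups is a universal analytic preorder by a theorem of Williams \cite{Wil13}, based on \cite{LR05}, and \cite[Theorem E]{PV21} transfers this to II$_1$ factors. But neither this universality nor its invariant versions for countable structures \cite{FMR11,CMR17} control what lies between the members of a family.

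We write $N \emb M$ if there is an embedding, i.e.\ a unital normal $*$-homomorphism, of $N$ into $M$. We write $N \semb M$ if $N \emb M^t$ for some $t > 0$, and $N \scong M$ if $N \cong M^t$ for some $t > 0$. Two II$_1$ factors are \emph{virtually isomorphic} if one of them embeds with finite index into an amplification of the other. A preorder on a standard Borel space $X$ is \emph{analytic} if its graph is the image of a standard Borel space under a Borel map. Every Borel preorder is analytic.

Our main result realizes every analytic preorder by a complete family. The basic case is the one where $\cR$ is the equality relation.

\begin{letterthm}\label{thm.families}
Let $\preceq$ be an analytic preorder on a standard Borel space $X$. Let $\cR$ be a Borel equivalence relation on $X$ with countable classes such that $x \preceq y$ for all $(x,y) \in \cR$. There exist separable II$_1$ factors $(M_x)_{x \in X}$ with the following properties.
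\begin{enumerate}
\item $M_x \emb M_y$ iff $M_x \semb M_y$ iff $x \preceq y$.
\item $M_x \cong M_y$ iff $M_x \scong M_y$ iff $M_x$ and $M_y$ are virtually isomorphic iff $(x,y) \in \cR$.
\item Every II$_1$ factor $N$ with $M_x \semb N \semb M_y$ satisfies $N \scong M_z$ for some $x \preceq z \preceq y$.
\item Every II$_1$ factor $N$ with $M_x \emb N \emb M_y$ satisfies $N \cong M_z$ for some $x \preceq z \preceq y$.
\end{enumerate}
\end{letterthm}

The factors $M_x$ are explicit generalized Bernoulli crossed products. As far as the order is concerned, Theorem \ref{thm.families} is optimal. Denote by $(\IIone,\emb)$ and $(\IIone,\semb)$ the partially ordered sets of separable II$_1$ factors modulo mutual embeddability, resp.\ mutual stable embeddability. Call a partially ordered set \emph{analytic} if it is isomorphic to the quotient of an analytic preorder $(X,\preceq)$ by the relation $x \preceq y \preceq x$. A closed interval is a subset of the form $\{z \mid x \leq z \leq y\}$ with $x \leq y$.

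\begin{letterthm}\label{thm.intervals}
For a partially ordered set $I$, the following are equivalent.
\begin{enumerate}
\item $I$ is isomorphic to a closed interval of $(\IIone,\emb)$.
\item $I$ is isomorphic to a closed interval of $(\IIone,\semb)$.
\item $I$ is analytic and has a least and a greatest element.
\end{enumerate}
\end{letterthm}

We single out some consequences. A family is called complete if it has properties 3 and 4 of Theorem \ref{thm.families}.

\begin{lettercor}\label{cor.examples}\mbox{}
\begin{enumerate}
\item The real line, the Turing degrees and every countable partially ordered set are realized by complete families of separable II$_1$ factors.
\item For every $\kappa \in \{1,2,3,\ldots\} \cup \{\aleph_0\}$, there is a separable II$_1$ factor $M$ such that, up to isomorphism, exactly $\kappa$ II$_1$ factors are mutually embeddable with $M$.
\item The cardinalities of the closed intervals of $(\IIone,\emb)$ are exactly $1,2,\ldots,\aleph_0,\aleph_1$ and $2^{\aleph_0}$.
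\item There is a closed interval of $(\IIone,\emb)$ that contains a copy of every closed interval of $(\IIone,\emb)$ as a closed subinterval.
\end{enumerate}
Statements 3 and 4 also hold for $(\IIone,\semb)$.
\end{lettercor}

Algebraic lattices appear in \cite{PV21} for a structural reason. The bottom factor $P$ used there has essentially one embedding into the top factor $P \rtimes K$, so that the interval is read off from the subgroup lattice of the countable group $K$. We work in the opposite regime. The factor $M_x$ typically has continuum many inequivalent embeddings into $M_y$, and for each of them the intermediate subfactors form a \emph{finite chain}. An embedding encodes a sequence $x = x_d \preceq \cdots \preceq x_0 = y$ together with a witness for each inequality, and its intermediate subfactors are copies of $M_{x_d},\ldots,M_{x_0}$.

This requires a factor $P$ with many embeddings into $P \rtimes K$, all having the same image up to unitary conjugacy. By a \emph{complete filtration} of a group $\cH$ we mean a decreasing sequence of subgroups $U_n$ of countable index, with $\bigcap_n U_n = \{e\}$, such that
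\begin{itemize}
\item[(F1)] for all $h \in \cH$ and $m \in \N$, there is an $n \in \N$ with $U_n \subseteq h U_m h^{-1}$,
\item[(F2)] every decreasing sequence of cosets $h_n U_n$ has a nonempty intersection.
\end{itemize}
These conditions are modeled on non-archimedean Polish groups with a complete left invariant metric, cf.\ \cite{Gao98}, but we do not use any topology on $\cH$. A countable subgroup $K \subg \cH$ is called \emph{admissible} if it is amenable and acts freely on every $\cH/U_n$.

\begin{letterthm}\label{thm.core}
Let $\cH$ be a group with a complete filtration. There exist a separable II$_1$ factor $P$ and an outer action $\al$ of $\cH$ on $P$ with the following property. If $K \subg \cH$ is admissible and $\theta : P \to (P \rtimes K)^t$ is an embedding, then $t \in \N$ and $\theta$ is unitarily conjugate to $\diag(\al_{h_1},\ldots,\al_{h_t})$ for some $h_1,\ldots,h_t \in \cH$.
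\end{letterthm}

We end with some comments on the proofs. The only input from deformation/rigidity theory is \cite[Lemma 3.5]{PV21}, recalled as Theorem \ref{thm.PV} below. Our proof of Theorem \ref{thm.core} adapts two devices from \cite[Section 5]{PV21}: marking subgroups of a free product by distinct Bernoulli weights, and excluding the flip by using different groups on the left and on the right. In Section \ref{sec.intermediate}, a matrix form of Choda's Galois correspondence \cite{Cho78} reduces Theorem \ref{thm.families} to a problem about subgroups up to conjugacy.

The main new construction is the solution of that problem in Section \ref{sec.groups}. To each witness of an inequality $x \preceq y$ we attach a self-embedding of index $3$ of a fixed countable abelian group. All compositions have a cyclic cokernel, which produces the finite chains. We then extend these self-embeddings to an action of an inverse limit of free groups, in which only positive words map the abelian group into itself. This excludes all unwanted embeddings.

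Our method does not describe the intervals with a prescribed endpoint, such as $R$ or $L(\F_2)$. Nor do we determine all possible isomorphism relations on an interval: Theorem \ref{thm.families} realizes the countable Borel ones. Global problems on the order, such as whether every separable II$_1$ factor embeds into a group factor \cite{CDI22,Ma26}, are not settled here.

\tableofcontents

\section{Embeddings into crossed products: proof of Theorem \ref{thm.core}}\label{sec.core}

We write $\N = \{1,2,\ldots\}$ and denote by $\Alt(Y)$ the group of finitely supported even permutations of a set $Y$. A group is \emph{minimally almost periodic} (m.a.p.) if all its finite dimensional unitary representations are trivial. Such a group has no proper subgroups of finite index. The group $\Alt(\N)$ is m.a.p., since it is simple and contains an infinite elementary abelian $2$-group. Any group generated by m.a.p.\ subgroups is m.a.p.

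Given countable groups $\Lambda_0 \subg \Lambda_1$ and a trace preserving action $\beta$ of $\Lambda_0$ on $(A_0,\tau)$, put
$$M(\Lambda_0,\Lambda_1,\beta) = (A_0,\tau)^{\Lambda_1} \rtimes (\Lambda_0 \times \Lambda_1) \; ,$$
where $(g,g')$ sends $a \in A_0$ in position $k$ to $\beta_g(a)$ in position $g k g'^{-1}$. As in \cite[Definition 3.1]{PV21}, $\cC$ is the class of nonamenable, weakly amenable groups in Ozawa's class $(\mathcal{S})$ in which all nontrivial elements have amenable centralizers. As noted there, $\cC$ contains every nonamenable subgroup of a free product of two infinite amenable groups. The following is \cite[Lemma 3.5]{PV21} in the special case of m.a.p.\ groups, where no finite index subgroups or unitary representations appear.

\begin{theorem}[Popa--Vaes]\label{thm.PV}
Let $\Lambda_0 \subg \Lambda_1$ and $\Lambda'_0 \subg \Lambda'_1$ be nonamenable icc groups, with $\Lambda_0,\Lambda_1$ m.a.p.\ and $\Lambda'_1 \in \cC$. Let $\beta$, $\beta'$ be trace preserving actions of $\Lambda_0$, $\Lambda'_0$ on separable amenable tracial von Neumann algebras $A_0, A'_0 \neq \C 1$. If $\theta : M(\Lambda_0,\Lambda_1,\beta) \to M(\Lambda'_0,\Lambda'_1,\beta')^t$ is an embedding, then $t \in \N$ and $\theta$ is unitarily conjugate to a finite direct sum of embeddings $\theta_0$ satisfying
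$$\theta_0\bigl(A_0^{\Lambda_1}\bigr) \subseteq M_d(\C) \ot (A'_0)^{\Lambda'_1} \quad\text{and}\quad \theta_0(u_{(g,g')}) = 1 \ot u_{\pi(g,g')} \; .$$
Here $\pi : \Lambda_0 \times \Lambda_1 \to \Lambda'_0 \times \Lambda'_1$ is an injective homomorphism of the form $\pi(g,g') = (\rho_0(g),\rho_1(g'))$ or of the form $\pi(g,g') = (\rho_1(g'),\rho_0(g))$.
\end{theorem}

Fix a group $\cH$ with a complete filtration $(U_n)$. Consider the countable $\cH$-set $\Omega = \bigsqcup_n \cH/U_n$ and call the orbits $\cH/U_n$ its \emph{levels}. Put $G_1 = \Alt(\N)$ and $G_0 = \Alt(\N \setminus \{1\})$. For $i \in \{0,1\}$, let $\Gamma_i$ be the free product of copies $G_i^\om$ of $G_i$ indexed by $\om \in \Omega$. We write $a_\om$ for the copy of $a \in G_1$ in $G_1^\om$. The group $\cH$ acts on $\Gamma_0 \subg \Gamma_1$ by $h(a_\om) = a_{h\om}$.

A \emph{label} is a triple $\lambda = (\om,\eta,a)$, where $\om,\eta \in \Omega$ lie in different levels and $a \in G_0$ has order $2$. We put $h\lambda = (h\om,h\eta,a)$ and
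$$\Lambda_\lambda = \langle a_\om \rangle \ast G_0^\eta \subg \Gamma_0 \quad , \quad J = \bigsqcup_\lambda \Gamma_0/\Lambda_\lambda \; .$$
The groups $\Lambda_\lambda$ are nonamenable. The group $\Gamma_0 \rtimes \cH$ acts on $J$, with $h \cdot g\Lambda_\lambda = h(g)\Lambda_{h\lambda}$. The \emph{color} of $j \in J$ is its orbit under $\Gamma_0 \rtimes \cH$.

Let $T$ be the Bass--Serre tree of $\Gamma_0$, see \cite{Ser80}. It has a \emph{central} vertex $g$ for every $g \in \Gamma_0$ and a vertex of \emph{type $\om$} for every coset $gG_0^\om$, with an edge between $g$ and $gG_0^\om$. Edges and central vertices have trivial stabilizers, so that a nontrivial element fixes at most one vertex. Since finite groups fix a vertex, every nontrivial locally finite subgroup of $\Gamma_0$ fixes a unique vertex.

For $j = g\Lambda_\lambda$ with $\lambda = (\om,\eta,a)$, the vertices $k$, $kG_0^\om$, $kG_0^\eta$ with $k \in g\Lambda_\lambda$ span a subtree $T_j$ that is invariant under the stabilizer of $j$ in $\Gamma_0$. Inside $T_j$, the central vertices have two neighbors, the vertex $kG_0^\om$ has the two neighbors $k$ and $ka_\om$, and the vertices of type $\eta$ have infinitely many neighbors.

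\begin{lemma}\label{lem.stabilizers}
If $j,j' \in J$ are distinct, the group $\Sigma$ of elements of $\Gamma_0$ fixing both $j$ and $j'$ is amenable.
\end{lemma}
\begin{proof}
Put $T' = T_j \cap T_{j'}$. If $T'$ is empty, $\Sigma$ fixes the vertex of $T_j$ closest to $T_{j'}$. If $T'$ is nonempty and bounded, $\Sigma$ again fixes a vertex. In both cases, $\Sigma$ is locally finite. If $T'$ is a ray or a line, $\Sigma$ embeds into the infinite dihedral group, because it acts freely on the edges.

In the remaining case, $T'$ is unbounded and has a vertex with at least three neighbors. Let $(\om,\eta,a)$ and $(\om',\eta',a')$ be the labels of $j$ and $j'$. The type of that vertex equals both $\eta$ and $\eta'$. Being an unbounded subtree of $T_j$, the tree $T'$ contains a path $k$, $kG_0^\om$, $ka_\om$. Since this path lies in $T_{j'}$, we get $\om = \om'$ and $a = a'$. The cosets $j$ and $j'$ both contain $k$, so that $j = j'$, a contradiction.
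\end{proof}

\begin{lemma}\label{lem.tree}
Let $\pi : \Gamma_0 \to \Gamma_0$ be an injective homomorphism. Assume that for every label $\lambda$, the group $\pi(\Lambda_\lambda)$ fixes a point $j_\lambda \in J$ of the same color as $e\Lambda_\lambda$. Then $\pi = (\Ad g) \circ h$ for some $g \in \Gamma_0$ and $h \in \cH$.
\end{lemma}
\begin{proof}
Let $v_\om$ be the vertex fixed by $\pi(G_0^\om)$ and let $\vphi(\om) \in \Omega$ be its type. Fix a label $\lambda = (\om,\eta,a)$. The label of $j_\lambda$ is $(\om',\eta',a)$ with $(\om',\eta') \in \cH \cdot (\om,\eta)$. The element $\pi(a_\om)$ preserves $T_{j_\lambda}$ and thus fixes the vertex of $T_{j_\lambda}$ closest to $v_\om$. Hence $v_\om \in T_{j_\lambda}$, and similarly $v_\eta \in T_{j_\lambda}$. The infinite group $\pi(G_0^\eta)$ acts freely on the edges of $T_{j_\lambda}$ at $v_\eta$, so that $\vphi(\eta) = \eta'$. As $\eta$ was arbitrary, $\vphi$ preserves the levels. Since $\vphi(\om) \in \{\om',\eta'\}$, it follows that $\vphi(\om) = \om'$. We have shown that
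\begin{equation}\label{eq.pairs}
(\vphi(\om),\vphi(\eta)) \in \cH \cdot (\om,\eta) \quad\text{whenever $\om,\eta$ lie in different levels.}
\end{equation}

The geodesic $[v_\om,v_\eta]$ lies in $T_{j_\lambda}$ for every choice of $a$. If it had an interior vertex of type $\vphi(\om)$, the two neighbors of this vertex on the geodesic would differ by $a_{\vphi(\om)}$ for every $a$, which is impossible. Exchanging $\om$ and $\eta$, there is no interior vertex of type $\vphi(\eta)$ either. So the geodesic has length $2$. Denote its midpoint by $g(\om,\eta) \in \Gamma_0$.

Three vertices of a tree at pairwise distance $2$ have a common neighbor. So $g(\om,\eta) = g(\om,\zeta) = g(\eta,\zeta)$ if $\om,\eta,\zeta$ lie in three different levels. Since there are infinitely many levels, $g(\om,\eta)$ is a constant $g$. Replacing $\pi$ by $(\Ad g^{-1}) \circ \pi$, we may assume that $g = e$. Then $\pi(G_0^\om) \subseteq G_0^{\vphi(\om)}$ and $j_\lambda = e\Lambda_{(\vphi(\om),\vphi(\eta),a)}$. The only nontrivial element of $G_0^{\vphi(\om)}$ fixing $j_\lambda$ is $a_{\vphi(\om)}$. Thus $\pi(a_\om) = a_{\vphi(\om)}$ for all $a \in G_0$ of order $2$, and hence for all $a \in G_0$.

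It remains to prove that $\vphi$ is given by an element of $\cH$. Write $o_n = eU_n \in \Omega$. By \eqref{eq.pairs}, we find $h_n \in \cH$ with $\vphi(o_n) = h_n o_n$ and $\vphi(o_{n+1}) = h_n o_{n+1}$. Then $h_{n+1}U_{n+1} = h_n U_{n+1} \subseteq h_n U_n$. By (F2), there is an $h \in \cH$ with $\vphi(o_n) = ho_n$ for all $n$. Let $\om \in \Omega$. By (F1), we can choose $n$ such that $U_n$ fixes $\om$ and $o_n$ is not in the level of $\om$. By \eqref{eq.pairs}, $(\vphi(o_n),\vphi(\om)) = (h'o_n,h'\om)$ for some $h' \in \cH$. Then $h^{-1}h' \in U_n$, so that $\vphi(\om) = h\om$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.core}]
Choose numbers $\mu_j \in (1/4,1/2)$, $j \in J$, such that $\mu_j = \mu_{j'}$ iff $j$ and $j'$ have the same color. Put $I = \Gamma_1 \times J$. Let $A$ be the abelian von Neumann algebra generated by independent projections $(p_i)_{i \in I}$ with $\tau(p_{(k,j)}) = \mu_j$. The group $\Gamma_0 \times \Gamma_1$ acts on $I$, and thus on $A$, by
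\begin{equation}\label{eq.action}
(g,g') \cdot (k,j) = (gkg'^{-1},gj) \; .
\end{equation}
Define $P = A \rtimes (\Gamma_0 \times \Gamma_1)$. This is a II$_1$ factor of the form $M(\Gamma_0,\Gamma_1,\beta)$, with base $A_0 = \bigotimes_{j \in J} (\C^2,\mu_j)$. We let $\cH$ act on $I$ by $h \cdot (k,j) = (h(k),hj)$ and on $P$ by
$$\al_h(p_i) = p_{h \cdot i} \quad , \quad \al_h(u_{(g,g')}) = u_{(h(g),h(g'))} \; .$$

The action $\al$ is outer. Indeed, if $\al_h = \Ad w$, the $\|\cdot\|_2$-norms of the Fourier coefficients of $w$ form a nonzero $\ell^2$-function on $\Gamma_0 \times \Gamma_1$ that is invariant under the action $k \mapsto h(g)kg^{-1}$ of $\Gamma_0 \times \Gamma_1$. This action has a finite orbit and, the group being m.a.p., a fixed point. So $h$ acts on $\Gamma_1$ as an inner automorphism. Since the $G_1^\om$ are pairwise nonconjugate, $h$ acts trivially on $\Omega$ and $h = e$.

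Fix an admissible subgroup $K \subg \cH$ and an embedding $\theta : P \to M^t$, where $M = P \rtimes K$.

\medskip\noindent\textbf{Step 1: a larger crossed product.}
Put $\Gt_i = \Gamma_i \rtimes K$. Since $K$ acts freely on $\Omega$, the group $\Gt_i$ is the free product of $K$ and the groups $G_i^\om$, where $\om$ runs through any set of orbit representatives. In particular, $\Gt_i$ is icc and every $G_1^\om$ is a free factor of $\Gt_1$. Since $G_0$ has a trivial centralizer in $G_1$, it follows that $G_0^\om$ has a trivial centralizer in $\Gt_1$. We have $\Omega \cong K \times \Z$ as a $K$-set, so that $\Gt_1$ embeds into $G_1 \ast (K \times \Z)$. Thus, $\Gt_1 \in \cC$.

Formula \eqref{eq.action} defines an action of $\Gt_0 \times \Gt_1$ on $\It = \Gt_1 \times J$. Let $\At \supseteq A$ be generated by independent projections $(p_i)_{i \in \It}$ as above, and put
$$\Mt = \At \rtimes_\sigma (\Gt_0 \times \Gt_1) \; .$$
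This is the factor $M(\Gt_0,\Gt_1,\beta')$ given by the action of $\Gt_0$ on $A_0$. Let $\bG \subg \Gt_0 \times \Gt_1$ be the group of pairs whose entries have the same image in $K$. For $k \in K$, the unitary $u_{(k,k)}$ implements $\al_k$. So we identify $M = A \rtimes \bG \subseteq \Mt$. Note that $g \cdot I = I$ if $g \in \bG$, and that $g \cdot I \cap I = \emptyset$ otherwise.

Since $K$ acts freely on the labels, the stabilizer of $(k,j) \in \It$ in $\Gt_0 \times \Gt_1$ is
\begin{equation}\label{eq.stab}
\{(g,k^{-1}gk) \mid g \in \Gamma_0 , \; gj = j\} \; .
\end{equation}
Two distinct points $(k,j)$ and $(k',j')$ have an amenable common stabilizer. This follows from Lemma \ref{lem.stabilizers} if $j \neq j'$, and from the amenability of the centralizer of $k'k^{-1}$ if $k \neq k'$.

By Theorem \ref{thm.PV}, we have $t \in \N$ and, inside $M_t(\C) \ot \Mt$, the embedding $\theta$ is unitarily conjugate to a direct sum of embeddings $\theta_0 : P \to M_d(\C) \ot \Mt$ with $\theta_0(A) \subseteq M_d(\C) \ot \At$ and $\theta_0(u_g) = 1 \ot u_{\pi(g)}$. In Steps 2 and 3, we fix such a summand, with $\pi,\rho_0,\rho_1$ as in Theorem \ref{thm.PV}.

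\medskip\noindent\textbf{Step 2: the image of $p_i$.}
Fix $i \in I$ and let $\Sigma_i$ be its stabilizer in $\Gamma_0 \times \Gamma_1$. We prove that $\pi(\Sigma_i)$ fixes a unique point $\psi(i) \in \It$ and that $\theta_0(p_i) = 1 \ot p_{\psi(i)}$.

Take $g \in \Gamma_1 \setminus \{e\}$ and put $i' = (e,g) \cdot i \neq i$. Since $\pi(\Sigma_i)$ is nonamenable, at most one point of $\It$ has a finite $\pi(\Sigma_i)$-orbit. Recall that a generalized Bernoulli action is ergodic if all orbits in the index set are infinite. If there were no finite orbit, we would thus have $\theta_0(p_i) \in M_d(\C) \ot 1$ and $\theta_0(p_{i'}) = \theta_0(p_i)$, contradicting the injectivity of $\theta_0$. So there is a unique fixed point $\psi(i)$, and
$$\theta_0(p_i) = q \ot p_{\psi(i)} + q' \ot (1-p_{\psi(i)})$$
for projections $q,q' \in M_d(\C)$. The same formula holds for $\theta_0(p_{i'})$, with $\psi(i)$ replaced by $\pi(e,g) \cdot \psi(i)$. This is a different point, because exactly one entry of $\pi(e,g)$ is trivial. Since $p_i$ and $p_{i'}$ commute, so do $q$ and $q'$.

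Put $\mu = \tau(p_i)$, $\nu = \tau(p_{\psi(i)})$ and $z = \nu q + (1-\nu)q'$. As $\theta_0$ preserves the normalized traces, $\tr(z) = \mu$ and $\tr(z^2) = \tau(p_ip_{i'}) = \mu^2$. Thus $z = \mu 1$. On the joint eigenspaces of $q$ and $q'$, the value of $z$ is $0$, $\nu$, $1-\nu$ or $1$. Since $\mu,\nu \in (0,1/2)$, we get that $\mu = \nu$, $q = 1$ and $q' = 0$.

\medskip\noindent\textbf{Step 3: $\theta_0$ is unitarily conjugate to $1 \ot \al_h$ for some $h \in \cH$.}
Write $\pi(g,g) = (\pi_1(g),\pi_2(g))$ for $g \in \Gamma_0$, and $\psi(e,e\Lambda_\lambda) = (k_\lambda,j_\lambda)$. By Step 2, $j_\lambda$ has the same color as $e\Lambda_\lambda$. By \eqref{eq.stab}, $\pi_1(\Lambda_\lambda)$ is a subgroup of $\Gamma_0$ fixing $j_\lambda$, and
\begin{equation}\label{eq.klambda}
\pi_2(g) = k_\lambda^{-1}\pi_1(g)k_\lambda \quad\text{for all $g \in \Lambda_\lambda$.}
\end{equation}
The groups $\Lambda_\lambda$ generate $\Gamma_0$, so Lemma \ref{lem.tree} applies to $\pi_1$. After a conjugacy, we may assume that $\pi_1 = h \in \cH$.

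Since $G_0^{h\eta}$ has a trivial centralizer, \eqref{eq.klambda} shows that $k_{(\om,\eta,a)}$ only depends on $\eta$. Call it $k_\eta$. If $\om,\eta$ lie in different levels, then $k_\eta^{-1}a_{h\om}k_\eta = \pi_2(a_\om) = k_\om^{-1}a_{h\om}k_\om$ for all $a \in G_0$ of order $2$, so that $k_\eta = k_\om$. So all $k_\lambda$ are equal. After a further conjugacy, $\rho_0$ and $\rho_1$ both agree with $h$ on $\Gamma_0$.

The locally finite group $\rho_1(G_1^\om)$ intersects the free factor $G_1^{h\om}$ of $\Gt_1$ nontrivially and is thus contained in it. We obtain an injective homomorphism $\delta : G_1 \to G_1$ that is the identity on $G_0$. For $n \geq 7$, the group $\Alt(\{1,\ldots,n\})$ is the centralizer in $G_1$ of $\Alt(\{n+1,n+2,\ldots\})$, so that $\delta$ restricts to an automorphism of it. This automorphism is the conjugation by a permutation commuting with $\Alt(\{2,\ldots,n\})$ and is therefore trivial. So $\rho_1 = h$ on all of $\Gamma_1$.

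Because $\Gamma_1 \not\subseteq \Gt_0$, the flipped form of $\pi$ is impossible. Thus, $\pi(g,g') = (h(g),h(g'))$. Then $\pi(\Sigma_i)$ fixes $h \cdot i$, and Step 2 gives $\theta_0(p_i) = 1 \ot p_{h \cdot i}$. So $\theta_0 = 1 \ot \al_h$.

\medskip\noindent\textbf{Step 4: the conjugacy takes place in $M$.}
We first construct unitaries $w_m \in P$ such that
\begin{equation}\label{eq.mixing}
\|E_M(x^*w_my)\|_2 \to 0 \quad\text{for all $x \in \Mt \ominus M$ and $y \in \Mt$.}
\end{equation}
Take distinct elements $g_m \in \{e\} \times \Gamma_1$ and finite sets $F_m$ increasing to $\It$. Choose a unitary $b_m \in A$ of trace zero that only depends on the coordinates in $I \setminus (F_m \cup g_m \cdot F_m)$. Put $w_m = b_mu_{g_m}$.

It suffices to check \eqref{eq.mixing} for $x = au_g$ and $y = a'u_{g'}$, where each of $a,a'$ is a finite, possibly empty, product of distinct elements $p_i - \tau(p_i)$, and where either $g \notin \bG$ or $a$ involves a coordinate $i_0 \notin I$. We claim that for $m$ large,
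$$E_A\bigl(\sigma_g^{-1}(a \, b_m \, \sigma_{g_m}(a'))\bigr) = 0 \; ,$$
which implies that $E_M(x^*w_my) = 0$. If $g \notin \bG$, the factor $\sigma_g^{-1}(b_m)$ has trace zero and depends on coordinates that lie outside $I$ and, for $m$ large, do not occur in the other factors. If $g \in \bG$, the same is true for the factor $\sigma_g^{-1}(p_{i_0} - \tau(p_{i_0}))$. So \eqref{eq.mixing} holds.

By Step 3, there is a unitary $v \in M_t(\C) \ot \Mt$ with $\diag(\al_{h_1}(x),\ldots,\al_{h_t}(x)) \, v = v \, \theta(x)$ for all $x \in P$. Apply $E_M$ entrywise and let $y_r$ be the $r$'th row of $v - E_M(v)$. Then $\al_{h_r}(x)y_r = y_r\theta(x)$, so that
$$\|E_M(y_r^*y_r)\|_2 = \bigl\|E_M(y_r^*y_r) \, \theta(\al_{h_r}^{-1}(w_m))\bigr\|_2 = \|E_M(y_r^*w_my_r)\|_2 \to 0 \; .$$
Hence $y_r = 0$ for all $r$, and $v \in M_t(\C) \ot M$.
\end{proof}

\section{Intermediate subfactors}\label{sec.intermediate}

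We keep the notation of Theorem \ref{thm.core}. If $L,K \subg \cH$ are countable and $hLh^{-1} \subseteq K$, we have the embedding
$$\theta_h : P \rtimes L \to P \rtimes K : \theta_h(xu_l) = \al_h(x)u_{hlh^{-1}} \; .$$
An intermediate subfactor for a direct sum of such embeddings may permute the summands. This is why finite extensions appear in the next statement.

\begin{proposition}\label{prop.intermediate}
Let $K \subg \cH$ be admissible, let $L \subg \cH$ be countable and m.a.p., and let $\theta : P \rtimes L \to (P \rtimes K)^t$ be an embedding.
\begin{enumerate}
\item We have $t \in \N$ and $\theta$ is unitarily conjugate to $\diag(\theta_{h_1},\ldots,\theta_{h_t})$, where $h_rLh_r^{-1} \subseteq K$.
\item Assume that every subgroup $L' \subg K$ containing an $\cH$-conjugate of $L$ is m.a.p.\ and is not a proper finite index subgroup of a subgroup of $\cH$. Then every factor $N$ with $\theta(P \rtimes L) \subseteq N \subseteq (P \rtimes K)^t$ is stably isomorphic to $P \rtimes L'$ for such a subgroup $L'$. If $t = 1$, then $N \cong P \rtimes L'$.
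\end{enumerate}
\end{proposition}
\begin{proof}
1.\ By Theorem \ref{thm.core}, we may assume that $\theta|_P = \diag(\al_{h_1},\ldots,\al_{h_t})$. Let $\Sigma \subg \cH$ be the countable group generated by $K$, $L$ and the $h_r$. Since $\al$ is outer, $P' \cap (P \rtimes \Sigma) = \C 1$. Put $D = \diag(u_{h_1},\ldots,u_{h_t}) \in M_t(\C) \ot (P \rtimes \Sigma)$. Then $D^*\theta(x)D = 1 \ot x$ for all $x \in P$. Therefore $D^*\theta(u_l)D = \gamma(l) \ot u_l$ for a unitary representation $\gamma$ of $L$, which must be trivial. So $\theta(u_l)$ is diagonal with entries $u_{h_rlh_r^{-1}}$, and these belong to $P \rtimes K$.

2.\ Put $N_1 = D^*ND$ and $V_g = \{a \in M_t(\C) \mid a \ot u_g \in N_1\}$ for $g \in \Sigma$. Then $V_gV_{g'} \subseteq V_{gg'}$, $V_g^* = V_{g^{-1}}$ and $1 \in V_l$ for all $l \in L$.

We repeat the averaging argument of \cite[Lemma 7.5]{PV21}. For $x \in N_1$, $y \in P$ and $b \in \cU(P)$,
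$$(1 \ot b) \, x(1 \ot yu_g^*) \, (1 \ot b^*)(1 \ot u_g) = (1 \ot b) \, x \, \bigl(1 \ot y\al_g^{-1}(b^*)\bigr) \in N_1 \; .$$
Since $P \subseteq P \rtimes \Sigma$ is irreducible, taking the closed convex hull over all $b$ gives $(\id \ot \tau)(x(1 \ot yu_g^*)) \in V_g$. So the $g$'th Fourier coefficient of $x$ lies in $V_g \ot P$. Thus, the subspaces $V_g \ot Pu_g$ span a $\|\cdot\|_2$-dense subspace of $N_1$.

Let $p$ be a minimal projection of the $*$-algebra $V_e$. For $a,b \in pV_gp$, we have $a^*b \in \C p$. So $pV_gp$ is either zero or spanned by a unitary $\gamma(g)$ on $p\C^t$. Then $\Lambda = \{g \in \Sigma \mid pV_gp \neq \{0\}\}$ is a subgroup containing $L$, and $\gamma$ is a projective representation of $\Lambda$.

For $C \in \cH/K$, let $z_C \in M_t(\C)$ be the diagonal projection onto the indices $r$ with $h_r^{-1}K = C$. Let $a \in V_g$. The entries $a_{rs}u_{h_rgh_s^{-1}}$ of $D(a \ot u_g)D^*$ belong to $P \rtimes K$. This means that $az_C = z_{gC}a$ for all $C$. In particular, $p$ commutes with all $z_C$, and $\gamma(g) \, pz_C \, \gamma(g)^* = pz_{gC}$ for $g \in \Lambda$. So $\Lambda$ preserves the finite set of cosets $C$ with $pz_C \neq 0$.

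Fix such a coset $h_r^{-1}K$. Then $L' = K \cap h_r\Lambda h_r^{-1}$ contains $h_rLh_r^{-1}$ and has finite index in $h_r\Lambda h_r^{-1}$. By assumption, $h_r\Lambda h_r^{-1} = L'$ and this group is m.a.p. The unitary representation $\Ad \gamma$ of $\Lambda$ is thus trivial, so that $pV_gp = \C p$ for all $g \in \Lambda$. We conclude that
$$(p \ot 1)N_1(p \ot 1) = p \ot (P \rtimes \Lambda) \cong P \rtimes L' \; .$$
If $t = 1$, we have $p = 1$.
\end{proof}

\section{Realizing analytic preorders by subgroups up to conjugacy}\label{sec.groups}

In this section, we prove the group theoretic counterpart of Theorem \ref{thm.families}.

\begin{theorem}\label{thm.groups}
Let $X$, $\preceq$ and $\cR$ be as in Theorem \ref{thm.families}. There exist a group $\cH$ with a complete filtration and admissible subgroups $(L_x)_{x \in X}$ with the following properties.
\begin{enumerate}
\item $L_x$ is conjugate in $\cH$ to a subgroup of $L_y$ iff $x \preceq y$. It is conjugate to $L_y$ iff $(x,y) \in \cR$.
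\item If $h \in \cH$ and $hL_xh^{-1} \subg L \subg L_y$, then $L$ is conjugate to $L_z$ for some $z \in X$.
\item Every $L_x$ is m.a.p.\ and is not a proper finite index subgroup of a subgroup of $\cH$.
\end{enumerate}
\end{theorem}

We write $V^{(Y)}$ for the group of finitely supported functions from a set $Y$ to an abelian group $V$, and $v\delta_y$ for the function with value $v$ at $y$ and $0$ elsewhere.

\subsection*{The graph of witnesses}

By \cite{FM77}, $\cR$ is the orbit equivalence relation of a Borel action of a countable free group $Q$. When $\cR$ is equality, one can take $Q = \{e\}$ throughout. Choose a zero-dimensional Polish topology on $X$, with the given Borel sets, that makes the action continuous, and embed $X$ as a closed subset of $\N^\N$, see \cite[Sections 7 and 13]{Kec95}. Let $Q$ act by left shifts on $Z = \Z^{Q \times \N}$. Through $x \mapsto (q^{-1}x)_{q \in Q}$, we view $X$ as a closed invariant subset of $Z$. We denote by $\infty \in Z \setminus X$ the constant function $0$.

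Since $\preceq$ is analytic, $\{(y,x) \mid x \preceq y\}$ is the projection of a closed set $\cA^0 \subseteq X \times X \times \N^\N$. Define the set $\cA \subseteq Z^3$ of \emph{arrows} to consist of
\begin{itemize}
\item the triples $(y,x,z) \in X \times X \times Z$ with $(q^{-1}y,q^{-1}x,z(q,\cdot)) \in \cA^0$ for all $q \in Q$,
\item the triples $a^x = (\infty,x,x)$ with $x \in X$.
\end{itemize}
The set $\cA$ is closed and $Q$-invariant. We say that $(y,x,z)$ is an arrow from $y$ to $x$. A \emph{path} is a word $a_1 \cdots a_d$ of consecutive arrows, read from left to right. The empty word counts as a path from any vertex to itself. Since $x \preceq qx \preceq x$, the preorder is $Q$-invariant. Therefore, for $x,y \in X$,
\begin{equation}\label{eq.paths}
x \preceq y \quad\text{iff}\quad \text{there is a path from $y$ to $x$.}
\end{equation}

Let $\cF$ be the countable directed set of nonempty finite subsets of $Q \times \N$. For $F \in \cF$, let $a_F$ be the restriction of $a \in \cA$ to the coordinates in $F$. The countable set $\cA_F = \{a_F \mid a \in \cA\}$ is the edge set of a directed graph with vertices in $\Z^F$. Let $\Pi_F$ be the free group on $\cA_F$. Let $\cG_F \subg \Pi_F$ be the fundamental group of this graph at $\infty_F$. It consists of the words describing closed walks at $\infty_F$, where an inverse letter means that an edge is traversed backward. Using the restriction maps, define
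$$\Pi = \varprojlim \Pi_F \quad\text{and}\quad \cG = \{g \in \Pi \mid g_F \in \cG_F \text{ for all } F \in \cF\} \; .$$
We view $\cA \subseteq \Pi$ and call $g \in \Pi$ \emph{positive} if it is a product of $d \geq 0$ arrows, not necessarily consecutive. Such an expression is unique.

\begin{lemma}\label{lem.words}\mbox{}
\begin{enumerate}
\item If $g \in \Pi$ and no reduced word $g_F$ contains an inverse letter, then $g$ is positive.
\item Let $w,w'$ be paths from $\infty$ to $x$, resp.\ $y$, and let $p \in \Pi$ be positive. Then $w'pw^{-1} \in \cG$ iff $p$ is a path from $y$ to $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
1.\ The restriction maps send letters to letters. So all $g_F$ have the same length, and their $i$'th letters form a compatible family. Since $\cA$ is closed, this family defines an element of $\cA$.

2.\ One implication is clear. If $w'pw^{-1} \in \cG$, then $p_F$ is represented by a walk from $y_F$ to $x_F$. Cancelling backtracks does not change the endpoints of a walk. So the reduced word $p_F$ is itself such a walk. As this holds for all $F$, the word $p$ is a path from $y$ to $x$.
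\end{proof}

\subsection*{An action that detects positive words}

Put $\D = \Z[1/2]$ and $\cB = \bigsqcup_{F \in \cF} \cA_F$. Define the countable abelian groups
$$B = \D \oplus \D^{(\cB)} \subseteq \Bt = \Q \oplus \D^{(\cB)} \; .$$
For every arrow $a$, define the automorphism $\phi_a$ of $\Bt$ by
\begin{equation}\label{eq.phi}
\phi_a(r,u) = \Bigl(3r + \sum_{F \in \cF} u(a_F) \, , \, u\Bigr) \; .
\end{equation}
Note that $\phi_a(B) \subseteq B$. For $p = a_1 \cdots a_d$, put $\phi_p = \phi_{a_1} \circ \cdots \circ \phi_{a_d}$. Let $\Bt_F \subg \Bt$ consist of the pairs $(r,u)$ with $u$ supported on $\bigsqcup_{F' \subseteq F} \cA_{F'}$. Then $\phi_a$ restricts to an automorphism of $\Bt_F$ that only depends on $a_F$.

Let $E_F$ be the set of edges $[k,kc]$, $k \in \Pi_F$, $c \in \cA_F$, of the Cayley tree of $\Pi_F$. The group $\Pi_F$ acts by left translation on $D_F = (\Bt/B)^{(E_F)}$. Put $V_F = \Bt \oplus D_F$. Writing $\bar b$ for the class of $b \in \Bt$ in $\Bt/B$, every arrow defines an automorphism of $V_F$ by
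\begin{equation}\label{eq.VF}
a \cdot (b,f) = \bigl(\phi_a(b) \, , \, a_F f + \bar b \, \delta_{[e,a_F]}\bigr) \; .
\end{equation}
The last term is a variant of the Fox derivative \cite{Fox53}. It records the places along a word where a vector lies outside $B$.

For $F' \supseteq F$, the restriction of \eqref{eq.VF} to $\Bt_{F'} \oplus D_F$ only depends on $a_{F'}$. It thus defines an action of the free group $\Pi_{F'}$ on $\Bt_{F'} \oplus D_F$. These actions are compatible and combine into an action of $\Pi$ on $V_F$. By construction,
\begin{equation}\label{eq.continuity}
\text{for every $v \in V_F$, there is an $F' \in \cF$ such that $g \cdot v = v$ whenever $g_{F'} = e$.}
\end{equation}
We identify $B$ with $B \oplus 0 \subseteq V_F$. If $p$ is positive and $b \in B$, then $p \cdot b = \phi_p(b)$, independently of $F$.

\begin{lemma}\label{lem.positive}
If $g \in \Pi$ and $g \cdot B \subseteq B$ inside every $V_F$, then $g$ is positive.
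\end{lemma}
\begin{proof}
Fix $F$ and consider the action of $\Pi_F$ on $\Bt_F \oplus D_F$. For $c \in \cA_F$, formula \eqref{eq.VF} gives
\begin{equation}\label{eq.inverse}
c^{-1} \cdot (b,0) = \bigl(\phi_c^{-1}(b) \, , \, -\overline{\phi_c^{-1}(b)} \, \delta_{[c^{-1},e]}\bigr) \; .
\end{equation}
By \eqref{eq.VF}, \eqref{eq.inverse} and induction on the length of $k \in \Pi_F$, the $D_F$-component of $k \cdot (b,0)$ is supported on the geodesic from $e$ to $k$, for every $b \in \Bt_F$.

Assume that $g_F$ contains an inverse letter. Write it as a reduced word $g_F = kc^{-1}p$, where $c \in \cA_F$ and $p = c_1 \cdots c_d$ with $c_i \in \cA_F$. We claim that there is a $b \in B \cap \Bt_F$ such that $b' = \phi_c^{-1}(\phi_p(b)) \notin B$. If $d = 0$, take $b = (1,0)$, so that $b' = (1/3,0)$. If $d \geq 1$, take $b = (0,\delta_c)$. Then $\phi_p(b) = (m,\delta_c)$ with $m = \sum_{i \, : \, c_i = c} 3^{i-1}$. Since $c_1 \neq c$, we have $m \in 3\Z$. Thus $b' = ((m-1)/3,\delta_c) \notin B$, proving the claim.

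Since $p \cdot (b,0) = (\phi_p(b),0)$, it follows from \eqref{eq.inverse} that
$$g \cdot (b,0) = k \cdot (b',0) - \bigl(0 \, , \, \overline{b'} \, \delta_{[kc^{-1},k]}\bigr) \; .$$
The word $kc^{-1}$ is reduced, so the edge $[kc^{-1},k]$ is not on the geodesic from $e$ to $k$. Hence $g \cdot (b,0)$ has a nonzero $D_F$-component, contradicting $g \cdot B \subseteq B$. We conclude by Lemma \ref{lem.words}.
\end{proof}

\subsection*{The group $\cH$}

Let $S$ be the locally finite group of signed permutations of $\N$ generated by $\Alt(\N)$ and the elements $s_{ij}$, $i \neq j$, that change the signs of the coordinates $i$ and $j$. It acts on $V^{(\N)}$ for every abelian group $V$. Define
$$W = \prod_{F \in \cF} V_F^{(\N)} \; ,$$
with its commuting actions of $S$ and $\Pi$. We embed $B^{(\N)}$ \emph{diagonally} into $W$. Inside $W \rtimes (S \times \Pi)$, consider
$$K = B^{(\N)} \rtimes S \quad\text{and}\quad \cH_0 = W \rtimes (S \times \cG) \; .$$
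The group $K$ is countable and amenable. If $p \in \Pi$ is positive, then $pKp^{-1} = \phi_p(B)^{(\N)} \rtimes S \subg K$.

\begin{lemma}\label{lem.K}\mbox{}
\begin{enumerate}
\item The group $K$ is m.a.p.
\item Let $p = a_1 \cdots a_d$ be positive and put $p_i = a_1 \cdots a_i$. The groups between $pKp^{-1}$ and $K$ are exactly the $d+1$ distinct groups $p_iKp_i^{-1}$, $0 \leq i \leq d$.
\item If $k \in W \rtimes (S \times \Pi)$ and $kKk^{-1} \subseteq K$, then $k \in Kp$ for a positive $p \in \Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
1.\ The kernel of a finite dimensional unitary representation contains $\Alt(\N)$. For distinct $i,j,l$, the elements $s_{ij}$ and $s_{il}$ are conjugate under $\Alt(\N)$. So the kernel contains $s_{ij}s_{il} = s_{jl}$ and hence all of $S$. It then contains $b\delta_i - s_{ij}(b\delta_i) = 2b\delta_i$ for all $b \in B$. Since $B = 2B$, the kernel equals $K$.

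2.\ We have $\phi_p(r,u) = (3^dr + \chi(u),u)$ for a homomorphism $\chi : \D^{(\cB)} \to \D$. So $(r,u) \mapsto r - \chi(u)$ induces an isomorphism $B/\phi_p(B) \cong \D/3^d\D \cong \Z/3^d\Z$. Since $\phi_{p_i}(B)$ contains $\phi_p(B)$ and has index $3^i$ in $B$, these are all the groups between $\phi_p(B)$ and $B$.

A group between $pKp^{-1}$ and $K$ has the form $W_0 \rtimes S$, where $W_0$ is $S$-invariant and $\phi_p(B)^{(\N)} \subg W_0 \subg B^{(\N)}$. Let $v \in W_0$ and $i \in \N$. Choosing $j \neq i$ outside the support of $v$, we get $2v(i)\delta_i = v - s_{ij}v \in W_0$. Also $3^dv(i)\delta_i \in W_0$, and so $v(i)\delta_i \in W_0$. As $\Alt(\N)$ is transitive, $W_0 = B_0^{(\N)}$ for a group $B_0$ between $\phi_p(B)$ and $B$.

3.\ Write $k = (v,s,p)$. Conjugating $B^{(\N)}$ by $k$, we see that $p \cdot B \subseteq B$ in every $V_F$. So $p$ is positive by Lemma \ref{lem.positive}. Conjugating $S$ by $k$, we see that $v - s'v$ lies in the diagonal copy of $B^{(\N)}$ for all $s' \in S$. Fix $i \in \N$ and $F,F' \in \cF$. Choose $s' \in \Alt(\N)$ such that $s'^{-1}(i)$ lies outside the supports of $v_F$ and $v_{F'}$. Evaluating $v - s'v$ at $i$ gives $v_F(i) = v_{F'}(i) \in B$. So $v \in B^{(\N)}$ and $k \in Kp$.
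\end{proof}

The whole construction is $Q$-equivariant. An element $q \in Q$ induces bijections $\cA_F \to \cA_{qF}$. It thus induces automorphisms of $\Pi$, $\cG$, $B$ and $\Bt$, and isomorphisms $V_F \to V_{qF}$ satisfying $q(g \cdot v) = q(g) \cdot q(v)$. Letting $Q$ act trivially on $S$, we define
$$\cH = \cH_0 \rtimes Q \quad\text{and}\quad L_x = a^x K (a^x)^{-1} \subg K \; .$$
Since $q(a^x) = a^{qx}$, we have $qL_xq^{-1} = L_{qx}$.

\begin{proof}[Proof of Theorem \ref{thm.groups}]
For $F \in \cF$, define the subgroup
$$U_F = \{(v,e,g) \in \cH_0 \mid g_F = e \text{ and } v_{F'} = 0 \text{ for all } F' \subseteq F\} \; .$$
Note that $qU_Fq^{-1} = U_{qF}$. Two elements $(v,s,g)$ of $\cH_0$ lie in the same left coset of $U_F$ iff they have the same data
\begin{equation}\label{eq.coset}
\bigl((v_{F'})_{F' \subseteq F} \, , \, s \, , \, g_F\bigr) \; .
\end{equation}
So $U_F$ has countable index in $\cH$. Take $F_n \in \cF$ increasing to $Q \times \N$ and put $U_n = U_{F_n}$. Then $\bigcap_n U_n = \{e\}$.

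By \eqref{eq.continuity} and \eqref{eq.coset}, every coset in $\cH_0/U_F$ is fixed by $U_n$ for $n$ large. Also, an element $(b,s') \in K$ that fixes the coset \eqref{eq.coset} must satisfy $s' = e$, and then $b = 0$. Since every $\cH$-conjugate of $U_m$ is an $\cH_0$-conjugate of some $U_F$, it follows that (F1) holds and that $K$ acts freely on every $\cH/U_m$. To check (F2), we may translate and assume that the decreasing cosets lie in $\cH_0$. Their data \eqref{eq.coset} are then compatible and define an element of $\cH_0$ that belongs to all of them. So $(U_n)$ is a complete filtration, and $K$ and its subgroups $L_x$ are admissible.

We next determine when $hL_xh^{-1} \subseteq L_y$. Write $h = h_0q$ with $h_0 \in \cH_0$ and $q \in Q$. The inclusion says that $(a^y)^{-1}h_0 \, a^{qx}$ conjugates $K$ into itself. By Lemma \ref{lem.K}, this holds iff
\begin{equation}\label{eq.transporter}
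h_0 = l \; a^y \, p \, (a^{qx})^{-1} \quad\text{with $l \in L_y$ and $p$ positive.}
\end{equation}
By Lemma \ref{lem.words}, the right hand side belongs to $\cH_0$ iff $p$ is a path from $y$ to $qx$. In that case,
\begin{equation}\label{eq.image}
hL_xh^{-1} = (la^y) \; pKp^{-1} \; (la^y)^{-1} \quad\text{and}\quad L_y = (la^y) \, K \, (la^y)^{-1} \; .
\end{equation}

1.\ By \eqref{eq.paths} and \eqref{eq.transporter}, $L_x$ is conjugate to a subgroup of $L_y$ iff $qx \preceq y$ for some $q \in Q$, i.e.\ iff $x \preceq y$. By Lemma \ref{lem.K}, the two groups in \eqref{eq.image} are equal iff $p$ is empty. So $L_x$ and $L_y$ are conjugate iff $y \in Qx$.

2.\ By \eqref{eq.image} and Lemma \ref{lem.K}, we have $L = (la^yp_i)K(la^yp_i)^{-1}$ for an initial segment $p_i$ of $p$. Let $z \in X$ be the endpoint of the path $a^yp_i$. Then $la^yp_i(a^z)^{-1}$ belongs to $\cH_0$ and conjugates $L_z$ onto $L$.

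3.\ The group $L_x \cong K$ is m.a.p. Assume that $L_x$ has finite index in $\Sigma \subg \cH$. Having no proper finite index subgroups, $L_x$ is normal in $\Sigma$. The image of $\Sigma$ in the free group $Q$ is finite, so that $\Sigma \subg \cH_0$. By \eqref{eq.transporter} and \eqref{eq.image}, an element of $\cH_0$ that normalizes $L_x$ has $p$ empty and thus lies in $L_x$. So $\Sigma = L_x$.
\end{proof}

\section{Complete families of II$_1$ factors: proof of Theorem \ref{thm.families}}

\begin{proof}[Proof of Theorem \ref{thm.families}]
Take $\cH$ and $(L_x)_{x \in X}$ as in Theorem \ref{thm.groups}. Let $P$ be the II$_1$ factor associated with $\cH$ by Theorem \ref{thm.core}, and define
$$M_x = P \rtimes L_x \; .$$
By Theorem \ref{thm.groups}, all hypotheses of Proposition \ref{prop.intermediate} hold with $L = L_x$ and with $L_y$ in the role of $K$.

1.\ If $x \preceq y$, there is an $h \in \cH$ with $hL_xh^{-1} \subseteq L_y$, and $\theta_h$ embeds $M_x$ into $M_y$. If $M_x \semb M_y$, Proposition \ref{prop.intermediate} provides such an $h$, so that $x \preceq y$.

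2.\ If $(x,y) \in \cR$, the groups $L_x$ and $L_y$ are conjugate and $M_x \cong M_y$. Conversely, assume that $M_x$ embeds with finite index into $M_y^t$. The embedding is a direct sum of embeddings $\theta_h$, and each summand has an image $P \rtimes hL_xh^{-1}$ of finite index in $M_y$. Then $hL_xh^{-1}$ has finite index in the m.a.p.\ group $L_y$. So it equals $L_y$, and $(x,y) \in \cR$.

3 and 4.\ If $M_x \semb N \semb M_y$, an amplification of $N$ is an intermediate subfactor for an embedding $M_x \to M_y^t$. By Proposition \ref{prop.intermediate}, $N \scong P \rtimes L'$, where $hL_xh^{-1} \subg L' \subg L_y$ for some $h \in \cH$. By Theorem \ref{thm.groups}, $L'$ is conjugate to some $L_z$, and $x \preceq z \preceq y$. Thus, $N \scong M_z$. If $M_x \emb N \emb M_y$, the same argument applies to $N$ itself with $t = 1$ and gives $N \cong M_z$.
\end{proof}

\section{Closed intervals: proof of Theorem \ref{thm.intervals} and Corollary \ref{cor.examples}}

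The necessity of the condition in Theorem \ref{thm.intervals} follows from a standard coding argument. Let $\cT$ be the compact metrizable space of tracial states on $C = C^*(\F_\infty)$ and write $N_\tau = \pi_\tau(C)''$. The extreme points of $\cT$ form a $G_\delta$ set. For each $n$, the condition $\dim N_\tau \leq n$ is closed, since it is expressed by the vanishing of Gram determinants. So the set $\cT_0$ of those $\tau$ for which $N_\tau$ is a II$_1$ factor is Borel. Every separable II$_1$ factor is isomorphic to $N_\tau$ for some $\tau \in \cT_0$.

\begin{lemma}\label{lem.analytic}
The relations $N_\sigma \emb N_\tau$ and $N_\sigma \semb N_\tau$ are analytic preorders on $\cT_0$.
\end{lemma}
\begin{proof}
For $0 < t \leq n$, we have $N_\sigma \emb N_\tau^t$ iff there are contractions $(x_g)_{g \in \F_\infty}$ in $M_n(\C) \ot N_\tau$ with
$$x_gx_h = x_{gh} \quad , \quad x_g^* = x_{g^{-1}} \quad\text{and}\quad (\Tr \ot \tau)(x_g) = t \, \sigma(g) \quad\text{for all $g,h \in \F_\infty$.}$$
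By the Kaplansky density theorem, each $x_g$ is represented by a sequence in the unit ball of $M_n(\C) \ot C$ that is Cauchy for the $2$-seminorm given by $\Tr \ot \tau$. The families of sequences in this unit ball form a Polish space. The Cauchy condition and the three displayed conditions are Borel in $\sigma$, $\tau$, $t$ and the family. So $\{(\sigma,\tau,t) \mid N_\sigma \emb N_\tau^t\}$ is analytic, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.intervals}]
Let $I$ be a closed interval for $\emb$ or for $\semb$. By Lemma \ref{lem.analytic}, the $\tau \in \cT_0$ for which the class of $N_\tau$ lies in $I$ form a nonempty analytic set. This set is the image of a continuous map defined on $\N^\N$. Pulling back the relation, we get an analytic preorder on $\N^\N$ with quotient $I$. So each of 1 and 2 implies 3.

Conversely, let $I$ be the quotient of an analytic preorder $(X,\preceq)$ with a least element $x_0$ and a greatest element $x_1$. Apply Theorem \ref{thm.families} with $\cR$ the equality relation. Then $x \mapsto M_x$ induces an order isomorphism of $I$ onto the interval between $M_{x_0}$ and $M_{x_1}$, both for $\emb$ and for $\semb$.
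\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.examples}]
1.\ For $\R$ and for countable partially ordered sets, use Theorem \ref{thm.families} with $\cR$ the equality relation. For the Turing degrees, take $X = \{0,1\}^\N$, let $\preceq$ be Turing reducibility and let $\cR$ be Turing equivalence. The isomorphism class of $M_x$ then only depends on the degree of $x$.

2.\ Let $X$ have $\kappa$ elements, put $x \preceq y$ for all $x,y \in X$ and let $\cR$ be equality. The factors $M_x$ are mutually embeddable and pairwise nonisomorphic. Every $N$ with $M_x \emb N \emb M_x$ is isomorphic to one of them.

3.\ By \cite{Bur78}, an analytic equivalence relation has either at most $\aleph_1$ or exactly $2^{\aleph_0}$ classes. Finite chains, the ordinal $\om+1$ and $[0,1]$ give the cardinalities $1,2,\ldots,\aleph_0$ and $2^{\aleph_0}$. Let $X$ be the space of linear orders on subsets of $\N$, and put $x \preceq y$ if $x$ embeds into $y$ or $y$ is not a well order. This is an analytic preorder with quotient $\om_1+1$, giving the cardinality $\aleph_1$.

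4.\ Write $\cN = \N^\N$. Take an analytic set $\cU \subseteq \cN \times \cN^2$ whose sections $\cU_c$ run through all analytic subsets of $\cN^2$, see \cite[Section 14]{Kec95}. Let $\preceq_c$ be the preorder generated by $\cU_c$. On $\cN \times \cN$, put $(c,x) \preceq (c',x')$ if $c = c'$ and $x \preceq_c x'$. Adjoin a least and a greatest element. The resulting preorder is analytic. Every analytic partially ordered set with a least and a greatest element is the quotient of some $\preceq_c$, and so is a closed interval in the quotient of $\preceq$. We conclude by Theorem \ref{thm.intervals}.
\end{proof}

\begin{thebibliography}{CIOS24}\setlength{\itemsep}{0pt}

\bibitem[Bur78]{Bur78} J.P. Burgess, Equivalences generated by families of Borel sets. \emph{Proc. Amer. Math. Soc.} \textbf{69} (1978), 323--326.

\bibitem[CDI22]{CDI22} I. Chifan, D. Drimbe and A. Ioana, Embedding universality for II$_1$ factors with property (T). \emph{Adv. Math.} \textbf{417} (2023), 108934.

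\bibitem[CH88]{CH88} M. Cowling and U. Haagerup, Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one. \emph{Invent. Math.} \textbf{96} (1989), 507--549.

\bibitem[Cho78]{Cho78} H. Choda, A Galois correspondence in a von Neumann algebra. \emph{T\^ohoku Math. J.} \textbf{30} (1978), 491--504.

\bibitem[CIOS24]{CIOS24} I. Chifan, A. Ioana, D. Osin and B. Sun, Wreath-like products of groups and their von Neumann algebras III: Embeddings. arXiv:2402.19461.

\bibitem[CJ83]{CJ83} A. Connes and V.F.R. Jones, Property T for von Neumann algebras. \emph{Bull. London Math. Soc.} \textbf{17} (1985), 57--62.

\bibitem[CMR17]{CMR17} F. Calderoni and L. Motto Ros, Universality of group embeddability. arXiv:1702.03787.

\bibitem[Con76]{Con76} A. Connes, Classification of injective factors. \emph{Ann. of Math.} \textbf{104} (1976), 73--115.

\bibitem[FM77]{FM77} J. Feldman and C.C. Moore, Ergodic equivalence relations, cohomology, and von Neumann algebras, I. \emph{Trans. Amer. Math. Soc.} \textbf{234} (1977), 289--324.

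\bibitem[FMR11]{FMR11} S.-D. Friedman and L. Motto Ros, Analytic equivalence relations and bi-embeddability. \emph{J. Symbolic Logic} \textbf{76} (2011), 243--266.

\bibitem[Fox53]{Fox53} R.H. Fox, Free differential calculus, I. \emph{Ann. of Math.} \textbf{57} (1953), 547--560.

\bibitem[Gao98]{Gao98} S. Gao, On automorphism groups of countable structures. \emph{J. Symbolic Logic} \textbf{63} (1998), 891--896.

\bibitem[Ioa10]{Ioa10} A. Ioana, W$^*$-superrigidity for Bernoulli actions of property (T) groups. \emph{J. Amer. Math. Soc.} \textbf{24} (2011), 1175--1226.

\bibitem[Kec95]{Kec95} A.S. Kechris, \emph{Classical descriptive set theory.} Graduate Texts in Mathematics \textbf{156}, Springer, 1995.

\bibitem[LR05]{LR05} A. Louveau and C. Rosendal, Complete analytic equivalence relations. \emph{Trans. Amer. Math. Soc.} \textbf{357} (2005), 4839--4866.

\bibitem[Ma26]{Ma26} M. Ma, Embeddings of ultraproducts into group von Neumann algebras. arXiv:2611.04926.

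\bibitem[MvN43]{MvN43} F.J. Murray and J. von Neumann, On rings of operators, IV. \emph{Ann. of Math.} \textbf{44} (1943), 716--808.

\bibitem[Oza02]{Oza02} N. Ozawa, There is no separable universal II$_1$-factor. \emph{Proc. Amer. Math. Soc.} \textbf{132} (2004), 487--490.

\bibitem[Pop03]{Pop03} S. Popa, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I. \emph{Invent. Math.} \textbf{165} (2006), 369--408.

\bibitem[PV21]{PV21} S. Popa and S. Vaes, W$^*$-rigidity paradigms for embeddings of II$_1$ factors. \emph{Comm. Math. Phys.} \textbf{395} (2022), 907--961. Numbering as in arXiv:2102.01664.

\bibitem[Ser80]{Ser80} J.-P. Serre, \emph{Trees.} Springer, 1980.

\bibitem[Wil13]{Wil13} J. Williams, Universal countable Borel quasi-orders. \emph{J. Symbolic Logic} \textbf{79} (2014), 928--954.

\end{thebibliography}

\end{document}
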